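# Classical Chaos and Exponential Decay of Green Functions at Almost Every Momentum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuvshinov and Kuzmin proposed exponential decay of the two-point Green function as a criterion of chaos for quantum fields, and derived its link with classical instability for a constant stability matrix. We treat the time-dependent case with a continuum of modes. For any analytic scalar interaction and any bounded ergodic ensemble of homogeneous solutions with positive entropy, the semiclassical Green function has an exponentially decaying component at almost every momentum. This follows from a general theorem: a matrix Schrödinger potential of positive entropy, generated by an analytic flow or a smooth diffeomorphism, has a positive Lyapunov exponent at almost every energy. No uniform hyperbolicity, mixing or small parameter is assumed.

## 1. Introduction

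Irregular motion is common in nonlinear field theories. It appears already in spatially homogeneous Yang–Mills fields and persists on a lattice [1]. Its quantum signatures have been sought in level statistics and, more recently, in the growth of commutators [2].

Kuvshinov and Kuzmin [3] suggested a simpler signature, the exponential decay of the connected two-point function. They showed semiclassically that, for finitely many degrees of freedom and constant eigenvalues of the stability matrix, some component of this function decays exponentially exactly when the motion is unstable. For non-constant eigenvalues, and for fields, they argued qualitatively that classical chaos leads to such decay.

The main difficulty lies in the passage to fields. Chaos of a homogeneous solution is a property of the mode with zero momentum. A mode of high momentum sees the background as a weak and slow perturbation, and could well remain stable. For a periodic background most such modes do remain stable, even when the orbit itself is unstable.

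Our purpose is to prove that chaos leaves at most a null set of stable momenta. By chaos we mean positive Kolmogorov–Sinai entropy. Section 2 reviews earlier results and then states and proves the theorems. Section 3 applies them to scalar and gauge fields and compares chaotic backgrounds with regular ones. Section 4 concludes.

## 2. Chaos criterion on a time-dependent background

A fluctuation mode obeys a one-dimensional Schrödinger equation in which time is the coordinate and the squared momentum is the energy. Zanchin, Maia, Craig and Brandenberger [4] and Bassett [5] showed that random noise destroys its stability bands. Bassett and Tamburini [6] treated chaotic backgrounds in the limit where they become white noise.

The general result for noise is due to Kotani [7], and for matrix potentials to Kotani and Simon [8]. If the past of a potential does not determine its future, the largest Lyapunov exponent is positive at almost every energy. This covers, for example, the doubling map [9]. It never applies to our problem, because a potential that is analytic in time is determined by its past.

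For invertible deterministic dynamics, the closest result we know is that of Avila, Damanik and Zhang [10]. They treat scalar Hölder potentials in discrete time over a subshift of finite type. They assume a fixed point and a measure with local product structure, and obtain positivity outside a discrete set of energies. Uniform bounds are known for special potentials over hyperbolic maps [11], and Bourgain [12] treated the mean exponent over the standard map. Theorem 2 below needs more regularity than [10] and allows a null exceptional set. In return it replaces all the structural assumptions by positivity of the entropy of the potential, and it includes flows and matrix potentials. This is what makes it applicable to field equations.

Consider $N$ real fields with

$$\mathcal L=\tfrac12\,\partial_\nu\varphi\cdot\partial^\nu\varphi-U(\varphi). \tag{2.1}$$

Homogeneous solutions satisfy $\ddot\varphi=-\nabla U(\varphi)$. A fluctuation of momentum $k$ satisfies

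$$-\ddot u+Q(t)u=Eu, \tag{2.2}$$

where $Q=-U''(\varphi(t))$ and $E=|k|^2$.

More generally, let $\Phi^t$ be a flow with an ergodic invariant probability measure $\mu$ of compact support $X$. Let $Q$ be a function on phase space with values in the real symmetric $N\times N$ matrices, and put $Q_x(t)=Q(\Phi^tx)$. Let $Y_x(t;E)$ be the symplectic matrix that propagates $(u,\dot u)$ in (2.2) from time $0$ to time $t$. The largest Lyapunov exponent is

$$\gamma(E)=\lim_{t\to\infty}\frac1t\int\log\|Y_x(t;E)\|\,d\mu(x).$$

We write $h(\mu)$ for the entropy of the flow and $h_Q$ for the entropy of the stationary process $Q_x(t)$.

As in [3], the semiclassical Green function is the inverse of the fluctuation operator with the growing terms removed. Let $P_i$ be the Oseledets projectors [13], with exponents $\lambda_i$. Let $g_i(t,t')$ be the upper right $N\times N$ block of $Y(t)P_iY(t')^{-1}$. Put $G=\sum_iG_i$, where

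$$G_i(t,t')=\begin{cases}\theta(t-t')\,g_i(t,t'),&\lambda_i<0,\\ -\theta(t'-t)\,g_i(t,t'),&\lambda_i>0,\\ \tfrac12\operatorname{sgn}(t-t')\,g_i(t,t'),&\lambda_i=0.\end{cases} \tag{2.3}$$

This is the usual construction by stable and unstable solutions, and $(\partial_t^2+E-Q)G=\delta(t-t')$. For constant $Q$ it gives the formula of [3], up to the factor $-i$.

The columns of $g_i(\cdot,t')$ are solutions with exponent $\lambda_i$. By symplectic duality, they are all zero only if every solution with exponent $-\lambda_i$ vanishes at $t'$. Hence, for $t'$ outside a discrete set,

$$\limsup_{t\to\infty}\frac1t\log\|g_i(t,t')\|=\lambda_i. \tag{2.4}$$

There are two cases.

a) If $\gamma(E)>0$, a component $G_i$ decays at the rate $\gamma(E)$. When $N=1$, the whole Green function does.

b) If $\gamma(E)=0$, no nonzero solution, and so no nonzero component, decays exponentially.

**Theorem 1.** *Let $U$ be real analytic. Let $\mu$ be an ergodic, compactly supported invariant probability measure of the homogeneous equations, with $h(\mu)>0$. Then $\gamma(|k|^2)>0$ for $k=0$ and for Lebesgue-almost every $k$. For each such $k$, case a) holds on $\mu$-almost every background.*

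**Theorem 2.** *Assume one of the following.*

*a) $\Phi^t$ is the flow of a real-analytic vector field on a finite-dimensional manifold, and $Q$ is real analytic.*

*b) $\Phi^j$, $j\in\mathbb Z$, are the iterates of a $C^\infty$ diffeomorphism of a compact manifold, $Q$ is $C^\infty$, and (2.2) is replaced by $u_{j+1}+u_{j-1}+Q_x(j)u_j=Eu_j$.*

*Let $\mu$ be any ergodic invariant probability measure with compact support. If $h_Q>0$, then $\gamma(E)>0$ for almost every real $E$.*

**Derivation of Theorem 1 from Theorem 2.** At $k=0$, equation (2.2) is the variational equation, and Ruelle's entropy inequality [14] gives $\gamma(0)>0$. For the other momenta it suffices to prove $h_Q=h(\mu)$.

All orbits in $X$ with the same function $Q(t)$ solve the same linear equation $\dddot\varphi=Q(t)\dot\varphi$. Its solutions with $(\varphi,\dot\varphi,\ddot\varphi)$ bounded on $\mathbb R$ form a finite-dimensional space. On this space the supremum norm is equivalent to the norm of the initial data. The flow is therefore equicontinuous on each fibre of the map $x\mapsto Q_x$, and each fibre has zero topological entropy. By the Ledrappier–Walters formula [15], $h(\mu)-h_Q$ is at most the mean topological entropy of the fibres. Hence $h_Q=h(\mu)$. ∎

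**Proof of Theorem 2.** Suppose that $\gamma$ vanishes on a set $A$ of positive measure. We shall prove $h_Q=0$. The idea is that, along an unstable manifold, the potential up to time $T$ can then be recovered from rational functions of subexponential degree. Such functions cannot produce exponentially many histories.

Three devices are borrowed. Transport along unstable manifolds at zero exponent is used in [10, 16]. Polynomial interpolation combined with harmonic measure comes from the theory of separately analytic functions [17]. Bounding entropy by algebraic complexity goes back to Yomdin [18].

We may assume $h(\mu)>0$. After rescaling time we may also assume that $f=\Phi^1$ is ergodic [19]. By Ruelle's inequality, $f$ has $d\ge1$ positive Lyapunov exponents. Fix $\lambda>0$ smaller than all of them. We use the following known facts.

**(I)** For $\operatorname{Im}z>0$, the solutions at energy $z$ that are square integrable at $+\infty$ are those with $u(0)=-m(z;x)\dot u(0)$. The same formula at $-\infty$ defines $m_-(z;x)$. In discrete time, $u_{-1}$ replaces $\dot u(0)$. These Weyl matrices are symmetric. Both $m$ and $-m_-$ are Herglotz functions, that is, analytic with positive imaginary part. They are locally bounded in $z$, uniformly on $X$. By the Kotani–Simon theorem [8], for almost every $x$,

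$$m(E+i0;x)=\overline{m_-(E+i0;x)}\quad\text{for almost every }E\in A. \tag{2.5}$$

**(II)** For almost every $x$, a neighbourhood of $x$ in its unstable manifold $W^u(x)$ has a parametrization $\sigma(s)$, with $s$ near $0\in\mathbb R^d$ and $\sigma(0)=x$, such that in local charts

$$s\mapsto\big(e^{\lambda j}(f^{-j}\sigma(s)-f^{-j}x)\big)_{j\ge0}$$

is an analytic map into $\ell^\infty$ in case a), and a $C^\infty$ map in case b). This is the Pesin–Ruelle theorem [14, 20] in Lyapunov–Perron form. Indeed, the nonlinear part of $f$ maps sequences of size $e^{-\lambda j}$ analytically, or smoothly, to sequences of size $e^{-2\lambda j}$. This gain absorbs the subexponential losses in the Oseledets estimates, so the implicit function theorem applies.

**(III)** There is a measurable partition $\xi$, with atoms contained in unstable manifolds, such that $f^{-1}\xi$ refines $\xi$ and $H(f^{-1}\xi\,|\,\xi)=h(\mu)<\infty$ [21]. To apply this in case a), cut off the vector field away from $X$.

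**(IV)** A family of $T\ge d$ real polynomials of degree at most $\nu$ in $d$ variables realizes at most $(C\nu T)^d$ sign patterns [22].

Steps 1–4 concern case a). Step 5 adapts them to case b), and Step 6 finishes both cases. Constants may depend on the base point $x$, but not on $s$, $n$ or $T$.

**Step 1. The Weyl matrix along an unstable manifold.** Choose a density point $E_0\in A$. Since $\gamma(E_0)=0$, continuity gives an integer $j$ and a small closed complex disc $D$ centred at $E_0$ with

$$\frac1j\int\sup_{z\in D}\log\|Y_x(-j;z)\|\,d\mu<\frac\lambda4.$$

The integrand is subadditive in $j$, and $\|Y^{-1}\|=\|Y\|$. Kingman's theorem therefore gives, for almost every $x$,

$$\|Y_x(t;z)^{\pm1}\|\le Ce^{\lambda|t|/4},\qquad t\le0,\ z\in D. \tag{2.6}$$

Let $X_0\subset X$ be a set of full measure on which (2.5), (II) and (2.6) hold. Fix $x\in X_0$ and write $Q_s=Q_{\sigma(s)}$. By (II), for $t\le0$ the difference $Q_s(t)-Q_0(t)$ is holomorphic in $s$ on a fixed complex polydisc, where it is $O(e^{-\lambda|t|})$. Solve

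$$\dot\Gamma=Y_x^{-1}\begin{pmatrix}0&0\\Q_s-Q_0&0\end{pmatrix}Y_x\,\Gamma,\qquad\Gamma(-\infty)=I.$$

The coefficient is $O(e^{-\lambda|t|/2})$, so successive approximations converge. The matrix $\Gamma(0)$ is holomorphic in $(z,s)$, is real for real arguments, and equals $I$ at $s=0$. Denote its blocks by $\Gamma_{ab}$.

The product $Y_x\Gamma$ is a fundamental matrix for $Q_s$, and it differs from $Y_x$ by $O(e^{-\lambda|t|/4})$. So $\Gamma(0)$ maps the initial data that are square integrable at $-\infty$ for $Q_0$ onto those for $Q_s$. This means that

$$m_-(z;s)\big(\Gamma_{22}-\Gamma_{21}m_-(z;0)\big)=\Gamma_{11}m_-(z;0)-\Gamma_{12}.$$

Take boundary values, conjugate, and use (2.5). Put $m_0=m(E+i0;0)$. Whenever $\sigma(s)\in X_0$, we obtain for almost every $E\in A\cap D$

$$m(E+i0;s)\,(\Gamma_{22}-\Gamma_{21}m_0)=\Gamma_{11}m_0-\Gamma_{12}. \tag{2.7}$$

Choose $A_0\subset A\cap D$ of positive measure on which $m_0$ is bounded. Rescale $s$ so that $\Gamma_{22}-\Gamma_{21}m_0$ is within $1/2$ of $I$ for $E\in A_0$ and complex $|s_i|\le2$. Put

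$$S=\{s\in[-1,1]^d:\sigma(s)\in X_0\}.$$

Solving (2.7) for $m$ gives a bounded holomorphic function of $s$. Its Taylor polynomial of degree $n$ approximates it on $S$ within $C2^{-n}$, uniformly for $E\in A_0$.

The restrictions to $S$ of the polynomials of degree at most $n$ form a space of dimension $J\le(n+1)^d$. Choose nodes $s_1,\dots,s_J\in S$ at which the interpolation determinant has at least half its supremum in modulus. By Cramer's rule the Lagrange polynomials satisfy $|\ell_j|\le2$ on $S$. The operator

$$\Delta g(s)=g(s)-\sum_{j=1}^J\ell_j(s)g(s_j)$$

annihilates the polynomials of degree at most $n$ on $S$.

Fix $s\in S$ and let $g(z)$ be an entry of $\Delta m(z;s)$. Then $|g(E+i0)|\le CJ2^{-n}$ almost everywhere on $A_0$. Each entry of $m$ is a linear combination of scalar Herglotz functions $v^{\mathsf T}mv$. Every such function $\psi$ satisfies $|\psi|^{1/2}\le\sqrt2\operatorname{Re}(-i\psi)^{1/2}$. Thus $|g|^{1/2}$ has a harmonic majorant that is at most $CJ$ on compact sets, and $g$ belongs to the Hardy class $H^{1/2}$.

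Let $\omega_z$ be harmonic measure in the upper half-plane. The Poisson and Jensen inequalities give

$$\log|g(z)|\le\int\log|g(E+i0)|\,d\omega_z\le\omega_z(A_0)\log(CJ2^{-n})+2\log(1+CJ).$$

So on every compact subset of the upper half-plane there is $c>0$ with

$$\sup_{s\in S}\|\Delta m(z;s)\|\le Ce^{-cn}. \tag{2.8}$$

**Step 2. Transformation kernels.** We recall the Gelfand–Levitan construction [23], with the bounds we need. All time derivatives of $Q_s$ are bounded uniformly for $s\in S$, since the orbits lie in $X$. Put $q=\max_X\|Q\|$ and $b=\sqrt q+1$.

Let $I+K$ be the Volterra operator that takes $\cos(\sqrt z\,t)I$ to the matrix solution with initial data $(I,0)$. Let $I+L$ be its inverse. On $0\le y\le t$ the kernels satisfy

$$K_{tt}-K_{yy}=Q(t)K,\qquad L_{tt}-L_{yy}=-LQ(y),$$

$$K(t,t)=-L(t,t)=\tfrac12\int_0^tQ,\qquad K_y(t,0)=L_y(t,0)=0. \tag{2.9}$$

Extend the kernels evenly in $y$ and put $\alpha=(t+y)/2$, $\beta=(t-y)/2$. Either kernel, denoted $Z$, then solves

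$$Z(\alpha,\beta)=\pm\tfrac12\Big(\int_0^\alpha Q+\int_0^\beta Q\Big)+\int_0^\alpha\!\!\int_0^\beta\mathcal QZ.$$

Here $\mathcal QZ$ is $Q(t)Z$ or $-ZQ(|y|)$. Iteration gives

$$\|Z\|\le\tfrac12qt\sum_j\frac{(q\alpha\beta)^j}{(j!)^2}\le\tfrac12qt\,e^{\sqrt q\,t}.$$

For $\beta\le\alpha$ we also have

$$Z_\alpha=\pm\tfrac12Q(\alpha)+\int_0^\beta\mathcal QZ\,d\beta',\qquad Z_\beta=Z_\alpha(\beta,\beta)+\int_\beta^\alpha\mathcal QZ\,d\alpha'.$$

By induction, each derivative costs at most a factor $C(1+t)$. Thus, for derivatives of any order $p$ on $0\le y\le t$,

$$\|\partial^pK\|+\|\partial^pL\|\le C_pe^{bt}. \tag{2.10}$$

Put $r(t)=L(t,0)$. For $\operatorname{Re}\kappa>b$, integration by parts and (2.9) show that

$$e^{-\kappa y}I+\int_y^\infty e^{-\kappa t}L(t,y)^{\mathsf T}dt$$

is a decaying solution at energy $-\kappa^2$, with derivative $-\kappa I$ at $y=0$. Since $m$ is symmetric, so is $r$, and

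$$\kappa\,m(-\kappa^2)=I+\int_0^\infty e^{-\kappa t}r(t)\,dt. \tag{2.11}$$

Define $F$ by $I+F=(I+L)(I+L)^*$. For $y\le t$ its kernel is $L(t,y)+\int_0^yL(t,v)L(y,v)^{\mathsf T}dv$. By (2.9), it satisfies $F_{tt}=F_{yy}$, $F(t,0)=r(t)$ and $F_y(t,0)=0$. Hence

$$F(t,y)=\tfrac12\big[r(t+y)+r(|t-y|)\big]. \tag{2.12}$$

**Step 3. Return to the time variable.** We claim that for every $p$

$$\sup_{s\in S}\|\Delta r(t;s)\|\le C_p\,n^{-p}e^{(b+2)t},\qquad t\ge0. \tag{2.13}$$

By (2.11), the Laplace transform of $\Delta r$ is $\kappa\,\Delta m(-\kappa^2)$. By (2.10), it is bounded by $CJ$ for $\operatorname{Re}\kappa\ge b+1$. By (2.8), it is bounded by $Ce^{-cn}$ on the boundary segment $\kappa=b+1-iy$, $1\le y\le2$. Seen from $b+2+i\zeta$, this segment has harmonic measure at least $c/(1+\zeta^2)$.

Let $g(t)=\theta(t)e^{-(b+2)t}\Delta r(t;s)$. The two-constants theorem bounds its Fourier transform:

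$$\|\hat g(\zeta)\|\le CJ\exp\big(-cn/(1+\zeta^2)\big).$$

Choose $\chi\in C_c^\infty(0,1)$ with integral $1$ and vanishing moments of orders $1,\dots,p-1$. Put $\rho=n^{1/4}$ and $g_\rho(t)=\int g(t+y/\rho)\chi(y)\,dy$. For $t\ge0$, Taylor's formula and (2.10) give $\|g-g_\rho\|\le C_pJ\rho^{-p}$. Also

$$\|g_\rho(t)\|\le\frac1{2\pi}\int\|\hat g(\zeta)\|\,|\hat\chi(-\zeta/\rho)|\,d\zeta.$$

The region $|\zeta|\le n^{1/3}$ contributes at most $C_pJn^{1/3}e^{-cn^{1/3}}$. The remaining region contributes less than any power of $1/n$, because $\hat\chi$ decreases rapidly and $|\zeta|/\rho\ge n^{1/12}$ there. Since $J\le(n+1)^d$ and $p$ is arbitrary, (2.13) follows.

**Step 4. Rational reconstruction of the potential.** Fix $\varepsilon>0$, let $T$ be a large integer, and take $n=\lceil e^{\varepsilon T}\rceil$. Call a quantity *negligible* if it is $O(e^{-aT})$ for every $a$, uniformly in $s\in S$ and $0<\tau\le T$. We prove:

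**(R)** *Up to a negligible error, every entry of $\int_0^\tau Q_s(t)\,dt$ is a rational function of $s$ of degree $O(n^2)$, with denominator positive on $S$.*

Work in $L^2(0,\tau;\mathbb R^N)$, letting operators act on matrices column by column. By (2.10) and $(I+L)^{-1}=I+K$, the operator $B=I+F$ satisfies

$$e^{-CT}\le B\le e^{CT}. \tag{2.14}$$

Put $w(y)=K(\tau,y)^{\mathsf T}$ and $v(y)=F(y,\tau)$. The identity $(I+K)B=(I+L)^*$ gives the Gelfand–Levitan equation $Bw=-v$. At $y=\tau$ it reads

$$\tfrac12\int_0^\tau Q_s=-F(\tau,\tau)-\int_0^\tau v(y)w(y)\,dy. \tag{2.15}$$

In (2.12), replace $r$ by $\tilde r(t;s)=\sum_j\ell_j(s)r(t;s_j)$. This defines $\tilde F$, $\tilde v$ and a self-adjoint $\tilde B$, all polynomial in $s$ of degree at most $n$. By (2.13), they differ negligibly from $F$, $v$ and $B$.

Let $\Pi$ be the orthogonal projection onto polynomials in $y$ of degree less than $n$. Jackson's theorem and (2.10) give $\|(I-\Pi)w\|\le C_p(T/n)^pe^{CT}$ for every $p$, which is negligible. For large $T$, (2.14) gives $\Pi\tilde B\Pi\ge\frac12e^{-CT}$ on the range of $\Pi$. Define $\tilde w=-(\Pi\tilde B\Pi)^{-1}\Pi\tilde v$. Then

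$$\Pi\tilde B\Pi(\tilde w-\Pi w)=\Pi\big[(v-\tilde v)+(B-\tilde B)w+\tilde B(I-\Pi)w\big],$$

so $\tilde w-w$ is negligible. We may therefore insert $\tilde F$, $\tilde v$ and $\tilde w$ in (2.15) with negligible error.

The matrix $\Pi\tilde B\Pi$ has size $Nn$, its entries have degree at most $n$, and it is positive definite on $S$. Cramer's rule proves (R).

**Step 5. Discrete time.** In case b), the equation for $\Gamma$ becomes a convergent product. By (II) and (2.6), $\Gamma$ is $C^\infty$ in $s$, with bounds uniform in $z\in D$. Jackson's theorem replaces the error $C2^{-n}$ of Step 1 by $C_pn^{-p}$ for every $p$. Hence (2.8) holds with right side $C_pn^{-p}$ for every $p$.

Let $\mathcal H$ be the half-line operator and $e_j$ the inclusion of $\mathbb R^N$ at site $j\ge0$. For $|z|\ge q+3$ we have $\|m\|\le1$ and

$$m(z)=-\sum_{j\ge0}M_jz^{-j-1},\qquad M_j=e_0^*\mathcal H^je_0.$$

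Apply the two-constants theorem in $|z|>q+3$, using a boundary arc in the upper half-plane. Cauchy's estimate on $|z|=q+4$ then gives $\|\Delta M_j\|\le C_pn^{-p}(q+4)^j$. This is negligible for $j\le2T$.

The recurrence $e_{j+1}=\mathcal He_j-e_jQ_s(j)-e_{j-1}$, with $e_{-1}=0$, gives

$$e_\tau=\mathcal H^\tau e_0+\sum_{j<\tau}\mathcal H^je_0w_j,\qquad w_{\tau-1}=-\sum_{j<\tau}Q_s(j).$$

It also shows that the change of basis between $(e_j)_{j<\tau}$ and $(\mathcal H^je_0)_{j<\tau}$, and its inverse, have norm at most $e^{CT}$. So the Gram matrix $B=(M_{i+j})_{i,j<\tau}$ satisfies (2.14). Orthogonality of $e_\tau$ to the earlier sites gives $Bw=-(M_{\tau+i})_{i<\tau}$. Replacing the $M_j$ by their interpolants and using Cramer's rule proves (R), with a sum in place of the integral.

**Step 6. Counting histories.** Let $\eta(x)$ be an entry of $\int_0^aQ_x(t)\,dt$, where $0<a\le1$. In case b), let it be an entry of $Q(x)$. Choose $c$ with $\mu(\eta=c)=0$, and let $\delta>0$. Define the partitions

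$$\mathcal P=\{\eta<c,\ \ \eta\ge c\},$$

$$\mathcal D=\{|\eta-c|>\delta,\ \ c-\delta\le\eta<c,\ \ c\le\eta\le c+\delta\}.$$

Write $\mathcal P^T=\bigvee_{j=0}^{T-1}f^{-j}\mathcal P$, and likewise $\mathcal D^T$.

By (R), for large $T$ each $\eta(f^j\sigma(s))$ with $j<T$ is within $\delta$ on $S$ of a rational function $R_j(s)$. This function has degree $O(n^2)$ and a denominator positive on $S$. By (IV), the functions $R_j-c$ have at most $(Cn^2T)^d=e^{2d\varepsilon T+o(T)}$ sign patterns on $S$. The sign pattern and the $\mathcal D^T$-atom of a point together determine its $\mathcal P^T$-atom.

For almost every atom of $\xi$, the conditional measure is carried by $X_0$ and by one unstable manifold. That manifold is second countable. So finitely many sets $\sigma(S)$ cover all but an arbitrarily small conditional mass $\varepsilon'$. For this conditional measure, the entropy of $\mathcal P^T$ given $\mathcal D^T$ is thus at most $(2d\varepsilon+\varepsilon'\log2)T+o(T)$.

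Since $\varepsilon$ and $\varepsilon'$ are arbitrary, bounded convergence gives $H(\mathcal P^T|\mathcal D^T\vee\xi)=o(T)$. Therefore

$$\limsup_{T\to\infty}\frac1TH(\mathcal P^T|\xi)\le H(\mathcal D). \tag{2.16}$$

It remains to remove the conditioning on $\xi$. By (III) and the chain rule,

$$Th(\mu)=H(f^{-T}\xi|\xi)\le H(\mathcal P^T|\xi)+\sum_{j<T}H(f^{-1}\xi\,|\,\xi\vee f^j\mathcal P^T).$$

Let $\mathcal F$ be the $\sigma$-algebra generated by all iterates of $\mathcal P$. By martingale convergence, the last sum divided by $T$ tends to $H(f^{-1}\xi|\xi\vee\mathcal F)$. If $\mathcal A$ is a finite partition coarser than $f^{-1}\xi$, then $\xi$ refines $f^i\mathcal A$ for all $i\ge1$. Pinsker's formula then gives

$$H(\mathcal A|\xi\vee\mathcal F)\le h(f,\mathcal A\vee\mathcal P)-h(f,\mathcal P)\le h(\mu)-h(f,\mathcal P).$$

Taking the supremum over $\mathcal A$ and using (2.16), we get $h(f,\mathcal P)\le H(\mathcal D)$. As $\delta\to0$ we have $H(\mathcal D)\to0$, so $h(f,\mathcal P)=0$.

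Countably many such partitions $\mathcal P$, with their iterates, generate the process $Q_x$. Hence $h_Q=0$. ∎

## 3. Consequences of the criterion

**Regular backgrounds.** Suppose the background has period $\tau$. In the variables $(|k|u,\dot u)$, the monodromy matrix $M$ differs from the rotation through $|k|\tau$ by $O(1/|k|)$. Let $\Omega$ be the standard symplectic matrix. The form $v^{\mathsf T}\Omega Mv$ is conserved by $M$, and it is definite when $|\sin(|k|\tau)|>C/|k|$. All solutions are then bounded. Together with Theorem 1, this gives the following contrast.

a) On a chaotic background, a decaying component exists at almost every momentum.

b) On a periodic background, stable or not, the fraction of momenta $|k|\le\Lambda$ with a decaying component tends to zero as $\Lambda\to\infty$.

Decay at $k=0$ alone also occurs at an unstable equilibrium, as in the $\varphi^4$ example of [3]. The dependence on momentum separates this from chaos.

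If $\mu$ is absolutely continuous on a compact regular energy surface, Pesin's formula [20] shows that $\gamma(0)>0$ implies $h(\mu)>0$. For such measures, classical chaos is equivalent to the criterion holding both at $k=0$ and at almost every $k$.

**An explicit theory.** Take

$$U=\tfrac14(\varphi_1^2-1)^2+\tfrac12\omega^2\varphi_2^2+\epsilon\,\varphi_1\varphi_2,\qquad\omega>0.$$

At $\epsilon=0$ there is a separatrix $\varphi_1=\sqrt2\operatorname{sech}t$, with $\varphi_2=a\cos\omega(t+t_0)$. The Melnikov function is

$$\int\dot\varphi_1\varphi_2\,dt=\sqrt2\,\pi a\omega\operatorname{sech}(\pi\omega/2)\sin\omega t_0,$$

and its zeros are simple. By the theorem of Holmes and Marsden [24], each fixed energy level above $1/4$ contains a horseshoe for small $\epsilon\ne0$. A horseshoe carries ergodic measures of positive entropy, and Theorem 1 applies to every one of them.

**Test fields.** Add a field $\chi$ with potential $\frac12W(\varphi)\chi^2$, where $W$ is analytic. Its mode equation about $\chi=0$ is scalar. If the process $W(\varphi(t))$ has positive entropy, the entire Green function (2.3) of $\chi$ decays exponentially at almost every momentum. If $\mu$ has the Kolmogorov property, this holds for every $W$ that is not constant almost everywhere, however weak the coupling. On an analytic torus with Diophantine frequencies, by contrast, all solutions are bounded for a set of momenta of positive measure [25].

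The commutator of two fluctuation operators is proportional to $\sum_ig_i$. By (2.4), it grows at the rate $\gamma(|k|^2)$. Thus the loss of stability bands found for noise in [4–6] holds, up to a null set, for deterministic chaos in flat space-time.

**Gauge fields.** In $SU(2)$ Yang–Mills theory, take $A_1^1=\varphi_1(t,x_3)$ and $A_2^2=\varphi_2(t,x_3)$, with all other components zero. The field equations reduce exactly to those of (2.1) with $U=\frac12g^2\varphi_1^2\varphi_2^2$. Every bounded ergodic ensemble of homogeneous solutions with positive entropy therefore satisfies the criterion at almost every momentum along the third axis.

Theorem 2 also covers inhomogeneous gauge fields. Consider Hamiltonian lattice gauge theory in temporal gauge, with a compact group, on a finite periodic lattice with at least three sites in each direction. A scalar test field of mass $m_\chi$ in a faithful representation obeys (2.2), where $Q$ is the covariant lattice Laplacian and $E=m_\chi^2$. The function $Q(t)$ determines the link variables and, by differentiation, the electric fields. Hence $h_Q=h(\mu)$. Every ergodic ensemble of positive entropy thus gives a decaying component at almost every mass. The rate is gauge invariant, because residual gauge transformations conjugate $Q$ by a constant orthogonal matrix.

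**Schrödinger operators.** For $N=1$, positivity of $\gamma$ almost everywhere is equivalent to the almost sure absence of absolutely continuous spectrum [7]. Under the regularity assumptions of Theorem 2, absolutely continuous spectrum therefore forces the potential to have zero entropy. In particular, there is no such spectrum for any nonconstant potential over a system with the Kolmogorov property, whether or not it is uniformly hyperbolic.

## 4. Conclusion

We have proved that positive entropy of a bounded homogeneous classical background forces an exponentially decaying component of the semiclassical Green function at almost every momentum. This establishes the implication argued qualitatively in [3] for arbitrary analytic scalar interactions, non-constant stability matrices and a continuum of modes. The underlying theorem holds for every compactly supported ergodic measure of an analytic flow, and every ergodic measure of a smooth diffeomorphism of a compact manifold, whenever the potential has positive entropy.

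The result concerns the Gaussian Green function, mode by mode. It cannot hold for all components in general, since a decoupled free field contributes an oscillating one. The rate cannot be uniform in momentum, since $\gamma(|k|^2)=O(1/|k|)$. We have not proved that decay at almost every nonzero momentum implies chaos, and we make no claim about the exact interacting propagator or about confinement.
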